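\documentclass[12pt]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}
\newtheorem*{rmks}{Remarks}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\dbar}{\bar\partial}
\newcommand{\wM}{\widetilde M}
\newcommand{\wX}{\widetilde X}
\newcommand{\hG}{\widehat\Gamma}
\newcommand{\tot}[1]{\bigl[\!\bigl[#1\bigr]\!\bigr]}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[K\"ahler groups acting on the line]
{The cup product lemma, K\"ahler groups acting on the line,
and orderability of rank one lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

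\begin{abstract}
Versions of the cup product lemma and of the Castelnuovo--de~Franchis
theorem are proved for actions on the real line by arbitrary
orientation-preserving homeomorphisms. A minimal action of the
fundamental group of a compact K\"ahler manifold is either conjugate
to an action by translations or, up to a central cyclic group, comes
from a holomorphic mapping onto a Riemann surface. Hence a K\"ahler
group has a nontrivial left-orderable quotient if and only if its
first Betti number is positive. The method also shows that cocompact
lattices in $Sp(n,1)$, $n\geq2$, and in $F_4^{-20}$ are not
left-orderable. For an action on the circle, the square of the Euler
class is shown to have nonnegative degree, and the case of equality
is determined.
\end{abstract}

\maketitle

\section*{Introduction}

The theorem of Castelnuovo and de~Franchis produces a mapping of a
compact K\"ahler manifold onto a curve from two independent
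holomorphic $1$-forms whose wedge product is zero. Gromov's cup product
lemma~\cite{Gr} says that, for suitable $L^2$ forms on an infinite
covering, the wedge product vanishes automatically. Napier and
Ramachandran~\cite{NR3} showed that many versions of this lemma follow
from Stokes' theorem applied to a positive form and a cutoff function.

These facts underlie the principle that a one-dimensional feature of
a K\"ahler group (the fundamental group of a compact K\"ahler
manifold) should come from a Riemann surface. The principle is known
for actions on trees~\cite{GS}, for filtered ends~\cite{DG},
\cite{NR2}, \cite{NR3}, and for the Bieri--Neumann--Strebel
invariant~\cite{De}. It was used in \cite{NR1} and~\cite{NR2} to show
that certain groups of homeomorphisms, namely Thompson's groups, are
not K\"ahler. In this paper, the principle is established for all
actions on the line. Such an action need not have an invariant metric
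or measure, or any differentiability.

All actions are by orientation-preserving homeomorphisms. An action is
\textit{minimal} if every orbit is dense.

\begin{thm}\label{line thm}
Let $X$ be a connected compact K\"ahler manifold, let
$\Gamma=\pi_1(X)$, and let $\rho\colon\Gamma\to\Homeo_+(\R)$ be a
minimal action. Then at least one of the following holds:
\begin{enumerate}
\item[(a)] The action is conjugate to an action by translations.
\item[(b)] There is a surjective holomorphic mapping $\Phi\colon X\to S$
with connected fibers onto a compact Riemann surface such that the
image under $\rho$ of the fundamental group of a general fiber is
cyclic (possibly trivial) and central in $\rho(\Gamma)$.
\end{enumerate}
\end{thm}

\begin{rmks}
1. Minimality is only a normalization. An action of a finitely
generated group on $\R$ with no global fixed point either has a closed
discrete orbit, which gives a homomorphism onto $\Z$, or is
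semiconjugate to a minimal action (see \cite{DNR}).

\noindent 2. The cyclic group in (b) may be infinite. Take
$X=S\times E$ with $S$ of genus at least~$2$ and $E$ an elliptic
curve. Let $\pi_1(S)$ act through a dense subgroup of
$\widetilde{PSL}_2(\R)$, and let $\pi_1(E)$ act through the center.
\end{rmks}

A countable group is left-orderable exactly when it acts faithfully
on $\R$ (see \cite{DNR}). So the first part of the following corollary
determines which K\"ahler groups have a nontrivial left-orderable
quotient.

\begin{cor}\label{order cor}
Let $\Gamma$ be a K\"ahler group.
\begin{enumerate}
\item[(a)] The group $\Gamma$ acts nontrivially on $\R$ if and only if
$b_1(\Gamma)>0$.
\item[(b)] If $\Gamma$ has a faithful minimal action on $\R$, then
$\Gamma$ is free abelian or is the fundamental group of a compact
Riemann surface of genus at least~$2$.
\end{enumerate}
\end{cor}

Part~(b) contains the theorem of~\cite{NR1} that Thompson's group $F$
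is not K\"ahler. Part~(a) is the K\"ahler counterpart of a theorem of
Witte Morris~\cite{W2} on finitely generated amenable groups. No
linearity or residual finiteness is assumed, so it applies, for
instance, to the groups without finite quotients constructed
in~\cite{HW}.

The orderability problem has been studied most for lattices.
Witte~\cite{W1} treated arithmetic groups of higher $\mathbb Q$-rank,
and Deroin and Hurtado~\cite{DH} proved that no irreducible lattice in
a connected semisimple Lie group with finite center and real rank at
least~$2$ is left-orderable. For differentiable actions, there are the
earlier theorems of Ghys~\cite{Gh1} and Burger and Monod~\cite{BM} in
higher rank, and of Navas~\cite{Na} for Kazhdan groups. As far as we
know, the following rank one cases have been open.

\begin{thm}\label{lattice thm}
Let $\Gamma$ be a cocompact lattice in $Sp(n,1)$ with $n\geq2$, a
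cocompact lattice in $F_4^{-20}$, or a torsion-free cocompact lattice
in $PU(n,1)$ with $b_1(\Gamma)=0$. Then every action of $\Gamma$ on
$\R$ is trivial. In particular, $\Gamma$ is not left-orderable.
\end{thm}

The third case includes the fundamental groups of all fake projective
planes~\cite{PY} and the torsion-free congruence lattices defined by
division algebras of odd prime degree~\cite{Cl}.

On the circle, the analogue of Theorem~\ref{line thm} is false. The
fundamental group of a Kodaira fibration acts on the circle at
infinity of the fiber. The Euler class is, up to sign, the relative
canonical class~\cite{Mo}, and its square is positive. It turns out
that the square of the Euler class is the only obstruction to
rigidity.

\begin{thm}\label{circle thm}
Let $(X,\eta)$ be a connected compact K\"ahler manifold of dimension
$n\geq2$, let $\rho$ be an action of $\Gamma=\pi_1(X)$ on the circle,
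and let $e\in H^2(X,\R)$ be its Euler class. Then
\[
\int_Xe^2\wedge\eta^{n-2}\geq0.
\]
If $\rho$ is minimal, then equality holds if and only if at least one
of the following holds:
\begin{enumerate}
\item[(a)] The action is conjugate to an action by rotations.
\item[(b)] There is a surjective holomorphic mapping $\Phi\colon X\to S$
with connected fibers onto a compact Riemann surface such that the
image under $\rho$ of the fundamental group of a general fiber is
finite and central in $\rho(\Gamma)$.
\item[(c)] The action is conjugate to a finite covering of the
projective action given by a homomorphism $\Gamma\to PSL_2(\R)$ with
dense image.
\end{enumerate}
\end{thm}

We do not classify the circle actions for which the inequality is
strict, and we do not treat nonuniform lattices.

The proofs begin with a harmonic measure in the sense of
Garnett~\cite{Ga}. It turns the leaves of the flat bundle associated
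to the action into graphs of harmonic functions $u(\cdot,s)$. For
circle actions, this idea goes back to Frankel~\cite{Fr} and
Thurston~\cite{Th} (see also \cite{AMN}). For the line, it is a
continuous version of the harmonic actions of Deroin, Kleptsyn, Navas,
and Parwani~\cite{DKNP}, which are also the starting point
of~\cite{DH}.

One would like to apply the Bochner formula of Siu~\cite{Si},
Sampson~\cite{Sa}, and Corlette~\cite{Co} along the leaves. The
difficulty is that the transverse measure $h\,ds$ is not invariant,
so integration by parts creates a term involving $\nabla h$. The main
point is that $h=\partial u/\partial s$, and that a second integration
by parts, \emph{across} the leaves, removes this term. The same device,
combined with a cutoff argument in the manner of~\cite{NR3}, gives the
cup product lemma.

The harmonic functions are constructed in Section~\ref{harmonic sect}.
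The Bochner formula appears in Section~\ref{bochner sect}, the cup
product lemma in Section~\ref{cup sect}, and the
Castelnuovo--de~Franchis theorem in Section~\ref{cdf sect}. The results
for the line are deduced in Section~\ref{line sect}, and
Theorem~\ref{circle thm} is proved in Section~\ref{circle sect}.

\section{Harmonic coordinates for an action}\label{harmonic sect}

In this section, $M$ is a connected compact Riemannian manifold with
universal covering $\wM$ and deck group $\Gamma$. We fix a point
$o\in\wM$ and a nonnegative function $\vartheta\in C_c^\infty(\wM)$ with
$\sum_\gamma\vartheta\circ\gamma^{-1}=1$. The letter $C$ denotes various
constants. By Harnack's inequality, every positive harmonic function
$f$ on $\wM$ satisfies
\begin{equation}\label{harnack}
|\nabla f|+|\nabla^2f|\leq Cf.
\end{equation}

Two situations are treated together. In the \textit{line case},
$\Gamma$ acts on $\R$ with no global fixed point, and we set
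$\hG=\Gamma$. In the \textit{circle case}, $\Gamma$ acts on $\R/\Z$, and
$\hG$ is the group of pairs consisting of an element of $\Gamma$ and a
lift to $\R$ of the corresponding homeomorphism. In both cases, $\hG$
acts on $\wM$ and on $\R$, and every orbit in $\R$ is unbounded in both
directions.

\begin{lem}\label{measure lemma}
There are nonzero Radon measures $\nu_x$ on $\R$, for $x\in\wM$, such
that $\gamma_*\nu_x=\nu_{\gamma x}$ for all $\gamma\in\hG$ and
$x\mapsto\nu_x(A)$ is harmonic for every bounded Borel set $A$. In the
circle case, we may take $\nu_x([0,1))=1$.
\end{lem}
\begin{proof}
For $\epsilon>0$, let $g_\epsilon$ be the minimal positive solution of
$(\epsilon-\Delta)g_\epsilon=\vartheta$ on $\wM$. Then
$\sum_\gamma g_\epsilon\circ\gamma^{-1}=1/\epsilon$. For a point $t$ of
the line or the circle, the measures
\[
\nu_x^{\epsilon,t}=\sum_{\gamma\in\Gamma}
g_\epsilon(\gamma^{-1}x)\,\delta_{\gamma t}
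\]
are equivariant, and
$(\epsilon-\Delta)\nu_x^{\epsilon,t}
=\sum_\gamma\vartheta(\gamma^{-1}x)\delta_{\gamma t}$.
In the circle case, the probability measures
$\epsilon\nu_x^{\epsilon,t}$ have Laplacian of mass at most
$2\epsilon$. We take a limit as $\epsilon\to0$ and lift it to $\R$.

In the line case, choose $b$ with $b>\gamma(0)$ for all $\gamma$ in a
finite symmetric generating set, and let $K=[0,b]$. Every orbit
contains points on both sides of $0$, and hence meets $(0,b)$. Choose
$\epsilon_j\to0$ and $t_j\to+\infty$, and let $\nu^j_x$ be the constant
multiple of $\nu_x^{\epsilon_j,t_j}$ for which $\nu^j_o(K)=1$.

Only finitely many translates of $\vartheta$ are nonzero on a given
ball in $\wM$, and $\gamma t_j\to+\infty$ for each $\gamma$. So, if $A$
is bounded and $j$ is large, the function $f(x)=\nu^j_x(A)$ satisfies
$\Delta f=\epsilon_jf$ on this ball. By Harnack's inequality, the
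sequence $\nu^j_x(\gamma^{-1}K)=\nu^j_{\gamma x}(K)$ is bounded locally
uniformly in $x$ for each $\gamma$. The interiors of the sets
$\gamma^{-1}K$ cover $\R$. Elliptic estimates and a diagonal argument
now give a subsequence converging vaguely to an equivariant harmonic
family with $\nu_o(K)\geq1$.
\end{proof}

We next reparametrize the line by means of these measures. Let
$F_t(x)$ be $\nu_x([0,t))$ for $t\geq0$ and $-\nu_x([t,0))$ for $t<0$.
Consider the harmonic functions
\[
F_{t,r}(x)=F_t(x)+r\,\nu_x(\{t\})\qquad(t\in\R,\ 0\leq r\leq1).
\]
By the maximum principle, two of these functions either coincide or
are strictly ordered at every point. Their values at $o$ fill an
interval $J$, which is open because the support of $\nu_o$ is
invariant. For $s\in J$, let $U(\cdot,s)$ be the one with $U(o,s)=s$.
The rule $(t,r)\mapsto(\gamma t,r)$ defines an action of $\hG$ on $J$ by
increasing homeomorphisms, and
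\begin{equation}\label{cocycle}
U(\gamma x,\gamma s)=U(x,s)+c_\gamma(x),
\qquad c_\gamma(x)=F_{\gamma0}(\gamma x).
\end{equation}

This action is semiconjugate to the given one and has no global fixed
point. In the circle case, $J=\R$, the central generator acts by
$s\mapsto s+1$, and $U(x,s+1)=U(x,s)+1$. If the given action is
minimal, then $\nu_o$ has full support, and $(t,r)\mapsto t$ defines a
continuous nondecreasing equivariant surjection
\begin{equation}\label{semiconj}
\varpi\colon J\to\R.
\end{equation}

For an interval $I=[s,t]\subset J$ with $s<t$, we set
\[
p_I=U(\cdot,t)-U(\cdot,s).
\]
This is a positive harmonic function with $p_I(o)=|I|$ and
$p_{\gamma I}\circ\gamma=p_I$. By Harnack's inequality, the functions
$p_I/|I|$ form a relatively compact subset of $C^\infty(\wM)$. Hence
$U$ and its derivatives in $x$ are Lipschitz in $s$, locally uniformly
in $x$. For almost every $s$, the difference quotients converge on a
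countable dense subset of $\wM$, and therefore in $C^\infty(\wM)$. The
limit
\[
h_s=h(\cdot,s)=\frac{\partial U}{\partial s}(\cdot,s)
\]
is a positive harmonic function. By \eqref{cocycle}, the measures
$h(x,s)\,ds$ on $J$ are equivariant.

The operators $\nabla$, $\dv$, $d$, $\partial$, and $\dbar$ will always
act in $x$ with $s$ fixed. By a \textit{density}, we mean the product
of $h$ and a $\hG$-invariant family of tensors; $\nabla h$ is an
example. If $w$ is a density, then $\int w\,ds$ descends to $M$. Here
the integral is over one period in the circle case. In the line case,
it is over $J$, and $w$ will have compact support in $s$, locally
uniformly in $x$. For a scalar density, we write
\[
\tot{w}=\int_M\Bigl(\int w\,ds\Bigr)dV.
\]
The divergence theorem on $M$ and the fundamental theorem of calculus
give
\begin{equation}\label{rules}
\tot{\dv w}=0\qquad\text{and}\qquad\tot{\partial_sf}=0
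\end{equation}
for a vector density $w$ and an invariant function $f$ which is
Lipschitz in $s$ (with the above support condition in the line case).
All of the expressions used below have locally bounded derivatives in
$x$, so differentiation under the integral sign is permitted.

The following is the analogue of the zero drift and bounded
displacement properties of~\cite{DKNP}.

\begin{prop}\label{coordinate prop}
In the line case, $J=\R$, and there is a smooth function $b$ on $\wM$
such that $u(x,s)=U(x,s)-b(x)$ has the following properties:
\begin{enumerate}
\item[(i)] $u(\gamma x,\gamma s)=u(x,s)$ for all $\gamma\in\Gamma$;
\item[(ii)] $u(x,\cdot)$ is a homeomorphism onto $\R$ and
$\partial_su=h$; and
\item[(iii)] $\Delta u=0$ and $|\nabla u|\leq C$ on $\wM\times\R$.
\end{enumerate}
\end{prop}
\begin{proof}
If $J$ has a finite endpoint, let $b$ be the limit of $U(\cdot,s)$ at
this endpoint. Then $b$ is harmonic, (i) holds, and
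$|\nabla u|\leq C|u|$ by \eqref{harnack}. The range $L$ of $u(x,\cdot)$
has $0$ as one endpoint. The other endpoint is either infinite for all
$x$ or an invariant harmonic function, so $L$ does not depend on~$x$.

If $J=\R$, begin with
$b(x)=\sum_\gamma\vartheta(\gamma^{-1}x)U(x,\gamma0)$. Then (i) holds,
and the range is $L=\R$ by Harnack's inequality. The function
$\Delta u=-\Delta b$ descends to $M$, and we may add a function on $M$
to $b$ so as to make it constant. Thus, in either event, $\Delta u=c_0$
is constant.

For $v\in L$, define $s(x,v)$ by $u(x,s(x,v))=v$, and let
\[
\mathcal E(v)=\int_M|\nabla u|^2(x,s(x,v))\,dV.
\]
For $\chi\in C_c^\infty(L)$, we have
\begin{align*}
\dv\bigl(h\chi(u)\nabla u\bigr)
&=h\chi'(u)|\nabla u|^2+\chi(u)\langle\nabla h,\nabla u\rangle
+c_0h\chi(u),\\
\partial_s\bigl(\chi(u)|\nabla u|^2\bigr)
&=h\chi'(u)|\nabla u|^2+2\chi(u)\langle\nabla h,\nabla u\rangle.
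\end{align*}
Applying \eqref{rules} and substituting $dv=h\,ds$, we get
\[
\tfrac12\int\chi'\mathcal E\,dv+c_0\vol(M)\int\chi\,dv=0.
\]
Hence $\mathcal E'=2c_0\vol(M)$. If $J$ had a finite endpoint, then we
would have $c_0=0$ and $\mathcal E(v)\to0$ as $v\to0$, and so
$\nabla u\equiv0$. By~(i), $\Gamma$ would then act trivially on $J$,
which is not the case. Thus $J=L=\R$. Since $\mathcal E\geq0$ on $\R$,
it follows that $c_0=0$ and that $\mathcal E$ is constant.

It remains to bound $\nabla u$. Let $B$ be a ball of a fixed small
radius about a point $x_0\in\wM$. For this paragraph, relabel the leaves
so that $u(x_0,s)=s$. By Harnack's inequality,
$C^{-1}\leq\partial_su\leq C$ on $B\times\R$, with $C$ independent
of~$x_0$. Hence $s(\cdot,v)$ is Lipschitz on $B$, and its gradient is at
most $C|\nabla u|(x,s(x,v))$. Let $\bar s(v)$ be its mean value on $B$.
The Poincar\'e inequality gives
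\[
\int_B|u(x,\bar s(v))-v|^2\,dV
\leq C\int_B|\bar s(v)-s(x,v)|^2\,dV\leq C\mathcal E.
\]
As $u(\cdot,\bar s(v))$ is harmonic, we get
$|\nabla u|^2(x_0,\bar s(v))\leq C\mathcal E$. The function $\bar s$ is
bi-Lipschitz and so takes every real value. This proves~(iii).
\end{proof}

\section{A Bochner formula along the leaves}\label{bochner sect}

In this section, we are in the line case. We assume that $M$ carries a
parallel form $\Omega$ such that $|\iota_v\Omega|=|v|$ for every tangent
vector~$v$. A K\"ahler form has this property. So do suitable multiples
of the parallel $4$-form on a quaternionic hyperbolic manifold and the
parallel $8$-form on a Cayley hyperbolic manifold, since the holonomy
groups are transitive on the unit sphere.

\begin{prop}\label{bochner prop}
The function $u$ of Proposition~\ref{coordinate prop} satisfies
$d(\iota_{\nabla u}\Omega)=0$. In particular, if $M$ is K\"ahler, then
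$u(\cdot,s)$ is pluriharmonic for every $s$.
\end{prop}
\begin{proof}
We work in an orthonormal frame $e_1,e_2,\dots$, write $\iota_j$ for
contraction with $e_j$, and sum over repeated indices. Set
\[
\xi=\nabla u,\qquad H=\nabla^2u,\qquad\alpha=\iota_\xi\Omega.
\]
Then $d\alpha=H_{kl}\,e^k\wedge\iota_l\Omega$ and
$d^*\alpha=-H_{kl}\iota_k\iota_l\Omega=0$. The Hodge Laplacian commutes
with parallel bundle maps~\cite{Ch}, and it annihilates $du$. So it
annihilates $\alpha$, and hence $d^*d\alpha=0$. Therefore the tensor
\[
T_{ij}=\langle e^i\wedge\iota_j\Omega,d\alpha\rangle
\]
satisfies
\begin{equation}\label{T facts}
\nabla_iT_{ij}=0,\qquad T_{ij}H_{ij}=|d\alpha|^2,\qquad
|T|\leq C|d\alpha|.
\end{equation}

Recall that
$\langle e^i\wedge\beta,e^k\wedge\beta'\rangle
=\delta_{ik}\langle\beta,\beta'\rangle
-\langle\iota_k\beta,\iota_i\beta'\rangle$.
Since $H$ is symmetric and trace-free, this gives
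$T_{ij}=Q_{ikjl}H_{kl}$, where
\[
Q_{ikjl}=\delta_{il}\delta_{kj}-\delta_{ij}\delta_{kl}
+\langle\iota_i\iota_k\Omega,\iota_j\iota_l\Omega\rangle.
\]
The tensor $Q$ is parallel, skew in $(i,k)$, skew in $(j,l)$, and
symmetric under the exchange of these two pairs. Thus $T$ and
$W_{kl}=Q_{ikjl}\xi_i\xi_j$ are symmetric, and
\begin{equation}\label{W facts}
W_{kl}\xi_k=0,\qquad
\nabla_kW_{kl}=Q_{ikjl}\xi_iH_{jk}=-T_{il}\xi_i.
\end{equation}
Because $\partial_su=h$, we also have $\partial_s\xi=\nabla h$ and
$(\partial_sT)(\xi,\xi)=\langle W,\nabla^2h\rangle$.

Let $\chi\in C_c^\infty(\R)$, and write $\chi$ and $\chi'$ for $\chi(u)$
and $\chi'(u)$. By \eqref{T facts} and \eqref{W facts},
\begin{align*}
\dv(h\chi\,T\xi)
&=\chi T(\nabla h,\xi)+h\chi'T(\xi,\xi)+h\chi|d\alpha|^2,\\
\dv(\chi\,W\nabla h)
&=-\chi T(\nabla h,\xi)+\chi\langle W,\nabla^2h\rangle,\\
\partial_s\bigl(\chi T(\xi,\xi)\bigr)
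&=2\chi T(\nabla h,\xi)+h\chi'T(\xi,\xi)
+\chi\langle W,\nabla^2h\rangle.
\end{align*}
Multiply the first identity by $3$, add the second, and subtract the
third. All of the derivatives of $h$ on the right cancel, and
\eqref{rules} gives
\[
3\tot{h\chi|d\alpha|^2}=-2\tot{h\chi'T(\xi,\xi)}.
\]

Now take $\chi=\tau^2$ with $\tau\in C_c^\infty(\R)$. Since $\xi$ is
bounded, $|T(\xi,\xi)|\leq C|d\alpha|$. The Schwarz inequality then gives
\[
\tot{h\,\tau(u)^2|d\alpha|^2}\leq C\tot{h\,\tau'(u)^2}
=C\vol(M)\int_\R\tau'(v)^2\,dv.
\]
We may choose $\tau$ equal to $1$ on $[-R,R]$ with
$\int(\tau')^2\leq C/R$. Letting $R\to\infty$, we get $d\alpha=0$ almost
everywhere, and hence everywhere. If $\Omega$ is a K\"ahler form, then
$d\alpha$ is a nonzero constant multiple of $\partial\dbar u$.
\end{proof}

\section{The cup product lemma for an action}\label{cup sect}

In this section and the next, $M=X$ is a K\"ahler manifold of dimension
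$n$ with K\"ahler form $\eta$, and both the line case and the circle
case are allowed. We set $d^c=-\sqrt{-1}(\partial-\dbar)$.

\begin{prop}[Cup product lemma]\label{cup prop}
If all of the functions $p_I$ are pluriharmonic, then
$\partial p_I\wedge\partial p_{I'}\equiv0$ for all intervals $I$
and~$I'$.
\end{prop}
\begin{proof}
We may assume that $n\geq2$. For almost every $s$, the function $h_s$
is pluriharmonic. Hence
\[
\Xi_s=h_s^{-1}\,dh_s\wedge d^ch_s\wedge\eta^{n-2}
\]
is a closed nonnegative form of type $(n-1,n-1)$. It is a density, and
$|\Xi_s|\leq Ch_s$ by \eqref{harnack}. For real functions $f$ and $g$,
define $(f,g)_s$ by
\[
df\wedge d^cg\wedge\Xi_s=(f,g)_s\,dV.
\]
This pairing is symmetric and nonnegative, and $(f,f)_s$ vanishes
exactly where $\partial f\wedge\partial h_s=0$ (see Lemma~5.1
of~\cite{NR3}).

In the line case, let $\tau_s=\tau(u(\cdot,s))$, where $\tau$ is the
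cutoff function at the end of Section~\ref{bochner sect}. In the circle
case, let $\tau_s=1$. For $t>s$, write $p=p_{[s,t]}$, so that
$\partial_tp=h_t$. Below, $\iiint$ denotes integration first over
$t\in(s,\infty)$, then over $s$ (over one period in the circle case),
and then over $X$. Because of the factor $e^{-p}$ and \eqref{harnack},
the integrals converge and may be differentiated in $x$.

Since $dd^cp=0$ and $d\Xi_s=0$, Stokes' theorem on $X$, applied to the
$(s,t)$-integral of $\tau_s^2e^{-p}h_t\,d^cp\wedge\Xi_s$, gives
\[
\iiint e^{-p}\Bigl(2\tau_sh_t(\tau_s,p)_s-\tau_s^2h_t(p,p)_s
+\tau_s^2(h_t,p)_s\Bigr)=0.
\]
We have $(h_t,p)_s=\frac12\partial_t(p,p)_s$, and $(p,p)_s=0$ at $t=s$.
Integration by parts in $t$ therefore replaces the last term by
$\frac12\tau_s^2h_t(p,p)_s$. Thus
\[
\iiint e^{-p}h_t\tau_s^2(p,p)_s=4\iiint e^{-p}h_t\tau_s(\tau_s,p)_s.
\]
By the Schwarz inequality and the equality
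$\int_s^\infty e^{-p}h_t\,dt=1$, it follows that
\[
\iiint e^{-p}h_t\tau_s^2(p,p)_s\leq16\tot{(\tau_s,\tau_s)_s}.
\]
In the circle case, the right-hand side is $0$. In the line case, it is
at most $C\tot{h\,\tau'(u)^2}\leq C/R$, because $\nabla u$ is bounded.

Hence $\partial p_{[s,t]}\wedge\partial h_s\equiv0$ for almost every $s$
and, by continuity, for every $t>s$. Taking differences in $t$ and
integrating in $s$, we get the claim when $I$ and $I'$ have disjoint
interiors. The claim is trivial for $I=I'$, and the general case
follows by subdivision.
\end{proof}

\section{Castelnuovo--de Franchis for an action}\label{cdf sect}

Throughout this section, we assume that the functions $p_I$ are
pluriharmonic and are not all constant. Let $\D$ be the unit disk and
let $G=\Aut(\D)\cong PSL_2(\R)$. The following observation will be used
twice.

\begin{lem}\label{character lemma}
If $f$ is a positive harmonic function on $\wX$ and $(f\circ\gamma)/f$
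is constant for each $\gamma\in\Gamma$, then $f$ is constant.
\end{lem}
\begin{proof}
The vector field $\nabla\log f$ descends to $X$, and its divergence is
$-|\nabla\log f|^2$.
\end{proof}

\begin{lem}\label{disk lemma}
There exist a homomorphism $\lambda\colon\Gamma\to G$, a surjective
$\lambda$-equivariant holomorphic mapping $\varphi\colon\wX\to\D$, and
positive harmonic functions $P_I$ on $\D$ with $p_I=P_I\circ\varphi$.
The group $\lambda(\Gamma)$ is either discrete and cocompact or dense
in~$G$.
\end{lem}
\begin{proof}
Let $\mathcal V$ be the complex vector space spanned by the holomorphic
functions on $\wX$ whose real part is one of the $p_I$. It is
$\Gamma$-invariant and contains a nonconstant function $f_0$. By
Proposition~\ref{cup prop}, $df\wedge df_0\equiv0$ for all
$f\in\mathcal V$.

We form the analytic configuration of $\mathcal V$ in the sense of
Weierstrass (see~\cite{We}). An \textit{element} is a linear map $l$
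from $\mathcal V$ to the holomorphic functions on a disk about $0$
whose image contains a nonconstant function. Two elements are
identified if they differ near $0$ by a change of parameter. An element
is \textit{primitive} if, near $0$, it does not factor through a map of
degree at least~$2$. Every element factors through a unique primitive
one: choose the parameter $z$ so that one of its functions is $c+z^m$,
and divide all exponents by their greatest common divisor.

The primitive elements form a (disconnected) Riemann surface $\Sigma$.
A chart is obtained by re-expanding an element about the points
near~$0$. With $z$ as above, a change of parameter between two such
re-expansions is multiplication by an $m$-th root of unity, so
primitivity makes the chart injective. The identity theorem shows that
$\Sigma$ is Hausdorff. The group $\Gamma$ acts holomorphically on
$\Sigma$, and each $f\in\mathcal V$ defines a holomorphic function
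$l\mapsto l(f)(0)$ on $\Sigma$.

Given $x\in\wX$, write the germ of $f_0-f_0(x)$ as $z^m$, where the germ
$z$ is not a proper power. By the factorization theorem of Mattei and
Moussu~\cite{MM}, every holomorphic germ $f$ with $df\wedge dz=0$ is a
convergent power series in $z$. Restricting to a fixed disk through $x$
on which $z$ is nonconstant, we see that the series for
$f\in\mathcal V$ converge on a common disk. Thus, near $x$, the
functions in $\mathcal V$ factor holomorphically through a primitive
element. Restriction to the same disk shows that this element is
unique. We obtain a nonconstant equivariant holomorphic mapping
$\wX\to\Sigma$ through which every $p_I$ factors.

The image is a connected Riemann surface carrying a nonconstant
positive harmonic function, so its universal covering is $\D$. Since
$\wX$ is simply connected, we may lift the mapping and the action. This
gives $\varphi$, $\lambda$, and the $P_I$.

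Let $K\subset\wX$ be a compact set with $\Gamma K=\wX$. The open set
$\varphi(\wX)$ contains a hyperbolic $\epsilon$-neighborhood of
$\varphi(K)$, and hence of itself. So $\varphi$ is surjective and
$\lambda(\Gamma)$ acts cocompactly on $\D$. In particular,
$\lambda(\Gamma)$ preserves no point of $\D$ and no geodesic. It fixes
no point of $\partial\D$, as one sees by applying
Lemma~\ref{character lemma} to the pullback of the Poisson kernel at
such a point. The Lie algebra of the closure of $\lambda(\Gamma)$ is
normalized by $\lambda(\Gamma)$, so it cannot have dimension $1$
or~$2$.
\end{proof}

We also regard $\lambda$ as a homomorphism on $\hG$. An increasing
homeomorphism $\hat g$ of $J=\R$ will be called a \textit{lift} of
$g\in G$ if
\[
P_{\hat gI}\circ g=P_I\qquad\text{for every interval }I.
\]
Each $\gamma\in\hG$ acts on $J$ as a lift of $\lambda(\gamma)$.
Products, inverses, and limits of lifts are lifts. With
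$y_0=\varphi(o)$, we have
\begin{equation}\label{length}
|\hat gI|=P_I(g^{-1}y_0)\qquad\text{and}\qquad|I|=P_I(y_0).
\end{equation}
By Harnack's inequality, the lifts of the elements of a compact subset
of $G$ are uniformly bi-Lipschitz. Let $\Pi$ be the group of lifts of
the identity.

\begin{thm}\label{cdf thm}
The group $\Pi$ is a trivial or infinite cyclic group of translations,
and it commutes with $\hG$. If $\lambda(\Gamma)$ is dense in $G$, then
$\Pi$ is infinite and $J/\Pi$ is equivariantly homeomorphic to
$\partial\D$.
\end{thm}
\begin{proof}
By \eqref{length}, $\Pi$ is a closed group of translations. If it
contained all translations, then $f=p_I/|I|$ would be independent of
$I$, and Lemma~\ref{character lemma} would make every $p_I$ constant.
So $\Pi$ is trivial or infinite cyclic. Every lift normalizes $\Pi$ and
preserves the orientation, and therefore commutes with $\Pi$.

Suppose that $\lambda(\Gamma)$ is dense. We first show that every
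element of $G$ has a lift. We have $|\nabla p_I|\leq C$ with $C$
independent of $I$. In the line case, this follows from
Proposition~\ref{coordinate prop}. In the circle case, it follows from
\eqref{harnack}, since a full period contributes the constant $1$
to~$p_I$. Each compact subset of $\D$ lies in the image of a compact
subset of $\wX$. So \eqref{length} shows that, for each compact set
$K\subset G$, there is a constant $C_K$ with
\[
|\gamma(s)-s-\gamma(0)|\leq C_K
\qquad\text{for all }s\in\R\text{ and all }\gamma\in\lambda^{-1}(K).
\]
Thus these elements are within $C_K$ of translations, and the
commutator of two of them moves each point by at most $4C_K$.

Given $g,g'\in G$, choose $\gamma_j$ and $\gamma_j'$ with
$\lambda(\gamma_j)\to g$ and $\lambda(\gamma_j')\to g'$. By the
Arzel\`a--Ascoli theorem, a subsequence of the commutators
$[\gamma_j,\gamma_j']$ converges to a lift of $[g,g']$. Since $G$ is
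generated by commutators, every element has a lift.

We thus get an action of $G$ on $J/\Pi$. It is nontrivial because the
$P_I$ are not all constant, and so it is faithful because $G$ is
simple. By \eqref{length}, the group $G_0$ of rotations about $y_0$ acts
by translations. As $G_0$ has torsion, $\Pi$ is nontrivial and $J/\Pi$
is a circle.

The action is continuous. For if $g_j\to g$, we may choose lifts with
$\hat g_j(0)$ bounded, and every limit of these is a lift of $g$. Hence
$G_0$ acts transitively. The stabilizer in $G$ of a point of $J/\Pi$ is
then a closed subgroup of dimension~$2$, that is, the stabilizer of a
point of $\partial\D$.
\end{proof}

\begin{rmk}
Suppose that $\Lambda=\lambda(\Gamma)$ is discrete. Then $\varphi$
induces a holomorphic mapping of $X$ onto the compact Riemann surface
$\Lambda\backslash\D$. Let $\Phi\colon X\to S$ be its Stein
factorization. Each component of the inverse image in $\wX$ of a
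general fiber is sent by $\varphi$ to a point with trivial stabilizer in
$\Lambda$. So the fundamental group of the fiber maps into
$\ker\lambda$. By definition, $\ker\lambda\subset\hG$ acts on $J$
through~$\Pi$.
\end{rmk}

\section{Proofs of the results for the line}\label{line sect}

We first collect what has been proved.

\begin{prop}\label{summary prop}
Suppose that $X$ is a compact K\"ahler manifold and that we are in the
line case. Then one of the following holds:
\begin{enumerate}
\item[(a)] The measure $\nu_x$ is independent of $x$, and $\Gamma$ acts
on $J$ by translations.
\item[(b)] The group $\Lambda=\lambda(\Gamma)$ is a cocompact Fuchsian
group, $N=\ker\lambda$ acts on $J$ through the cyclic group $\Pi$, and
the sequence
\begin{equation}\label{exact}
0\to H^1(\Lambda,\R)\to H^1(\Gamma,\R)\to H^1(N,\R)^\Gamma\to0
\end{equation}
is exact.
\end{enumerate}
\end{prop}
\begin{proof}
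The $p_I$ are pluriharmonic by Proposition~\ref{bochner prop}. If they
are all constant, then (a) holds. Otherwise, Section~\ref{cdf sect}
applies.

The pullback under $\varphi$ of the Poincar\'e area form descends to a
closed nonnegative $(1,1)$-form $\theta\not\equiv0$ on $X$. Its
cohomology class is nonzero, since $\int_X\theta\wedge\eta^{n-1}>0$. Up
to a nonzero factor, this class is the real Euler class of the action of
$\Gamma$ on $\partial\D$. So this action does not lift to the line, and
Theorem~\ref{cdf thm} shows that $\lambda(\Gamma)$ is not dense.

Thus $\Lambda$ is discrete and cocompact. The space $H^2(\Lambda,\R)$ is
spanned by the area class, so it injects into $H^2(\Gamma,\R)$. The
five-term exact sequence now gives \eqref{exact}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{line thm}]
We apply Proposition~\ref{summary prop}. In case~(a), $\nu_o$ is an
invariant Radon measure. By minimality, it has full support and no
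atoms. Its distribution function therefore conjugates $\rho$ to an
action by translations.

In case~(b), the equivariant surjection \eqref{semiconj} shows that
$\rho(N)$ is cyclic and central in $\rho(\Gamma)$. The remark at the end
of Section~\ref{cdf sect} provides $\Phi$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{order cor}]
If $b_1(\Gamma)>0$, then $\Gamma$ acts nontrivially by translations.
Conversely, suppose that $\Gamma$ acts nontrivially. Restricting to a
component of the complement of the set of global fixed points, we may
assume that we are in the line case. Recall that $\Gamma$ has no global
fixed point in $J$.

In case~(a) of Proposition~\ref{summary prop}, we get a nonzero
homomorphism $\Gamma\to\R$. In case~(b), suppose first that $N$ acts
nontrivially on $J$. Then $N\to\Pi$ gives a nonzero element of
$H^1(N,\R)^\Gamma$. If instead $N$ acts trivially, then $\Lambda$ acts
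nontrivially on $J$. So $\Lambda$ is not generated by elements of finite
order, and $\Lambda\backslash\D$ has positive genus. In either event,
\eqref{exact} gives $b_1(\Gamma)>0$. This proves~(a).

Now let the action be faithful and minimal. In case~(a), $\Gamma$ is a
finitely generated subgroup of $\R$. In case~(b), $N\cong\rho(N)$ is
cyclic and central, and $\Gamma$ is torsion-free. If $N$ were infinite,
then \eqref{exact} would make $b_1(\Gamma)=b_1(\Lambda)+1$ odd, which is
impossible for a K\"ahler group. So $\Gamma\cong\Lambda$ is a
torsion-free cocompact Fuchsian group.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{lattice thm}]
The complex hyperbolic case is contained in Corollary~\ref{order cor}.
In the other cases, we may pass to a subgroup of finite index, because
$\Homeo_+(\R)$ has no torsion. So we may assume that $\Gamma=\pi_1(M)$
for a compact quaternionic or Cayley hyperbolic manifold $M$. If the
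action is nontrivial, then, as above, we may assume that we are in the
line case.

Let $\Omega$ be the parallel $4$-form or $8$-form. By
Proposition~\ref{bochner prop}, the Hessian $H=\nabla^2u$ satisfies
$H_{kl}\,e^k\wedge\iota_l\Omega=0$. In other words, at each point $x$,
the endomorphism $H$ lies in the Lie algebra of the stabilizer of
$\Omega$ in $GL(T_x\wM)$. This Lie algebra is
$\mathfrak{sp}(n)\oplus\mathfrak{sp}(1)$ or $\mathfrak{spin}(9)$
(see~\cite{Co}), and it consists of skew-symmetric endomorphisms. Hence
$H=0$. A negatively curved manifold has no nonzero parallel vector
field, so $\nabla u=0$. By Proposition~\ref{coordinate prop}(i),
$\Gamma$ then acts trivially on $J$, which is a contradiction.
\end{proof}

\section{Actions on the circle}\label{circle sect}

We now consider the circle case, with $M=X$ a K\"ahler manifold of
dimension $n\geq2$. The cocycle in \eqref{cocycle} can no longer be
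removed, and we use Thurston's averaged connection instead (see
\cite{Th}, \cite{AMN}). All integrals in $s$ are over one period, so
$\int h\,ds=1$.

The $1$-form $\omega=\int h\,dU\,ds$ on $\wX$ satisfies
$\gamma^*\omega=\omega+dc_\gamma$. The coordinate $v=U(x,s)$ identifies
the flat bundle with fiber $J/\Z$ with a principal circle bundle, and
$dv-\omega$ is a connection on this bundle. The Euler class is
invariant under semiconjugacy (see~\cite{Gh2}). So $d\omega$ descends to
a form on $X$ which represents $\pm e$.

Let $a=\partial U-\omega^{1,0}$. This family of $(1,0)$-forms is
$\hG$-invariant, and
\begin{equation}\label{a facts}
\partial_sa=\partial h,\qquad\int ha\,ds=0,\qquad
d(a+\bar a)=-d\omega.
\end{equation}
Define forms on $X$ by
\[
\kappa=\int\partial h\wedge a\,ds\qquad\text{and}\qquad
\varepsilon=\int\dbar h\wedge a\,ds=\int\partial h\wedge\bar a\,ds.
\]
The two expressions for $\varepsilon$ agree because
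$\int\partial_s(\bar a\wedge a)\,ds=0$; in particular, $\varepsilon$ is
real. Since $\int dh\,ds=0$, we have
\[
d\omega=\int dh\wedge(a+\bar a)\,ds=\kappa+2\varepsilon+\bar\kappa.
\]

Set $\sigma=\partial\bar a+\varepsilon$. Then \eqref{a facts} gives
\begin{equation}\label{da}
\partial\bar a=\sigma-\varepsilon,\qquad
\dbar a=-\sigma-\varepsilon,\qquad\dbar\bar a=-\bar\kappa,
\end{equation}
as well as $\partial_s\sigma=\partial\dbar h$ and
$\int h\sigma\,ds=0$. Therefore
\[
\sigma=\partial\dbar U-\int h\,\partial\dbar U\,ds.
\]
Since $U$ is harmonic, $\sqrt{-1}\sigma$ is a real primitive
$(1,1)$-form. By the Hodge--Riemann relations, the forms
$\sigma\wedge\sigma\wedge\eta^{n-2}$ and
$\kappa\wedge\bar\kappa\wedge\eta^{n-2}$ are nonnegative, and the first
vanishes only where $\sigma=0$.

For a density $\beta$ with values in $4$-forms, we now write
$\tot{\beta}$ for $\int_X(\int\beta\,ds)\wedge\eta^{n-2}$. For a
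$4$-form $\beta$ on $X$, we write $[\beta]=\int_X\beta\wedge\eta^{n-2}$.

\begin{prop}\label{euler prop}
We have
\[
\int_Xe^2\wedge\eta^{n-2}
=12\tot{h\,\sigma\wedge\sigma}+6[\kappa\wedge\bar\kappa].
\]
\end{prop}
\begin{proof}
Let
\[
A=\tot{\dbar h\wedge a\wedge\partial\bar a}\qquad\text{and}\qquad
B=\tot{\bar a\wedge a\wedge\partial\dbar h}.
\]
We first apply Stokes' theorem to $h\,a\wedge\partial\bar a$. The form
$\dbar\partial\bar a=\partial\bar\kappa$ does not depend on $s$, so the
term containing it drops out by \eqref{a facts}. Using \eqref{da}, we
get
\begin{equation}\label{first}
A=-\tot{h\,\dbar a\wedge\partial\bar a}
=\tot{h\,\sigma\wedge\sigma}-[\varepsilon^2].
\end{equation}
In particular, $A$ is real, and so
$A=\tot{\partial h\wedge\bar a\wedge\dbar a}$.

Next, we have
\[
\dbar(\bar a\wedge a\wedge\partial h)
=\bar\kappa\wedge\partial h\wedge a
+\partial h\wedge\bar a\wedge\dbar a
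-\bar a\wedge a\wedge\partial\dbar h,
\]
so Stokes' theorem gives $B=A+[\kappa\wedge\bar\kappa]$.

Finally, since $\partial\bar a=-2\varepsilon-\dbar a$, we have
\[
\partial_s(\bar a\wedge a\wedge\partial\bar a)
=\dbar h\wedge a\wedge\partial\bar a
+\partial h\wedge\bar a\wedge(2\varepsilon+\dbar a)
+\bar a\wedge a\wedge\partial\dbar h.
\]
Integration gives $2A+2[\varepsilon^2]+B=0$, and hence
\[
3A+2[\varepsilon^2]+[\kappa\wedge\bar\kappa]=0.
\]
Together with \eqref{first}, this shows that
$[\varepsilon^2]=3\tot{h\,\sigma\wedge\sigma}+[\kappa\wedge\bar\kappa]$.
The claim follows because
$[d\omega\wedge d\omega]=4[\varepsilon^2]+2[\kappa\wedge\bar\kappa]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{circle thm}]
The inequality follows from Proposition~\ref{euler prop}.

In each of the cases (a), (b), and (c), we have $e^2=0$. Indeed, $e=0$
in case~(a). In case~(b), a nonzero multiple of $e$ is the Euler class
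of an action which factors through the orbifold fundamental group
of~$S$. In case~(c), a nonzero multiple of $e$ is represented by the
pullback of the area form under a smooth equivariant mapping to $\D$.

Conversely, suppose that $\rho$ is minimal and that equality holds.
Then $\sigma\equiv0$. So $\partial\dbar U$ is independent of $s$, and
the $p_I$ are pluriharmonic. If they are all constant, then $\rho$
preserves a probability measure, and minimality gives~(a). Otherwise,
Section~\ref{cdf sect} applies, and $\Pi$ contains $\Z$ as a subgroup of
finite index.

If $\lambda(\Gamma)$ is discrete, then the kernel of $\lambda$ acts on
$J/\Z$ through the finite group $\Pi/\Z$, which commutes with $\Gamma$.
The surjection \eqref{semiconj} and the remark at the end of
Section~\ref{cdf sect} then give~(b).

If $\lambda(\Gamma)$ is dense, then, by Theorem~\ref{cdf thm}, $J/\Z$ is
an equivariant finite covering of $\partial\D$. The image of $\Gamma$ is
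dense in the corresponding connected finite covering group of $G$, so
the action on $J/\Z$ is minimal. The interiors of the fibers of the
mapping $J/\Z\to\R/\Z$ induced by \eqref{semiconj} form a proper open
invariant set, which must be empty. This mapping is therefore a
conjugacy, and (c) holds.
\end{proof}

\begin{thebibliography}{DKNP}

\bibitem[AMN]{AMN} M.~Adachi, Y.~Matsuda, H.~Nozawa, \textit{Harmonic
measures and rigidity for surface group actions on the circle},
arXiv:2207.08411.

\bibitem[BM]{BM} M.~Burger, N.~Monod, \textit{Bounded cohomology of
lattices in higher rank Lie groups}, J. Eur. Math. Soc. \textbf{1}
(1999), 199--235.

\bibitem[Ch]{Ch} S.-S.~Chern, \textit{On a generalization of K\"ahler
geometry}, in Algebraic geometry and topology, Princeton Univ. Press,
1957, 103--121.

\bibitem[Cl]{Cl} L.~Clozel, \textit{On the cohomology of Kottwitz's
arithmetic varieties}, Duke Math. J. \textbf{72} (1993), 757--795.

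\bibitem[Co]{Co} K.~Corlette, \textit{Archimedean superrigidity and
hyperbolic geometry}, Ann. of Math. \textbf{135} (1992), 165--182.

\bibitem[De]{De} T.~Delzant, \textit{L'invariant de
Bieri--Neumann--Strebel des groupes fondamentaux des vari\'et\'es
k\"ahl\'eriennes}, Math. Ann. \textbf{348} (2010), 119--125.

\bibitem[DG]{DG} T.~Delzant, M.~Gromov, \textit{Cuts in K\"ahler
groups}, in Infinite groups: geometric, combinatorial and dynamical
aspects, Progr. Math. \textbf{248}, Birkh\"auser, 2005, 31--55.

\bibitem[DH]{DH} B.~Deroin, S.~Hurtado, \textit{Non left-orderability
of lattices in higher rank semi-simple Lie groups}, arXiv:2008.10687.

\bibitem[DKNP]{DKNP} B.~Deroin, V.~Kleptsyn, A.~Navas, K.~Parwani,
\textit{Symmetric random walks on $\mathrm{Homeo}^+(\mathbf R)$}, Ann.
Probab. \textbf{41} (2013), 2066--2089.

\bibitem[DNR]{DNR} B.~Deroin, A.~Navas, C.~Rivas, \textit{Groups,
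orders, and dynamics}, arXiv:1408.5805.

\bibitem[Fr]{Fr} S.~Frankel, \textit{Harmonic analysis of surface group
representations to $\mathrm{Diff}(S^1)$ and Milnor type inequalities},
preprint, \'Ecole Polytechnique, 1996.

\bibitem[Ga]{Ga} L.~Garnett, \textit{Foliations, the ergodic theorem
and Brownian motion}, J. Funct. Anal. \textbf{51} (1983), 285--311.

\bibitem[Gh1]{Gh1} \'E.~Ghys, \textit{Actions de r\'eseaux sur le
cercle}, Invent. Math. \textbf{137} (1999), 199--231.

\bibitem[Gh2]{Gh2} \'E.~Ghys, \textit{Groups acting on the circle},
Enseign. Math. \textbf{47} (2001), 329--407.

\bibitem[Gr]{Gr} M.~Gromov, \textit{K\"ahler hyperbolicity and
$L_2$-Hodge theory}, J. Differential Geom. \textbf{33} (1991),
263--292.

\bibitem[GS]{GS} M.~Gromov, R.~Schoen, \textit{Harmonic maps into
singular spaces and $p$-adic superrigidity for lattices in groups of
rank one}, Publ. Math. IH\'ES \textbf{76} (1992), 165--246.

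\bibitem[HW]{HW} W.~Hu, P.~Wu, \textit{Projective surfaces with
infinite fundamental group and trivial profinite completion},
arXiv:2611.17847.

\bibitem[MM]{MM} J.-F.~Mattei, R.~Moussu, \textit{Holonomie et
int\'egrales premi\`eres}, Ann. Sci. \'Ecole Norm. Sup. \textbf{13}
(1980), 469--523.

\bibitem[Mo]{Mo} S.~Morita, \textit{Characteristic classes of surface
bundles and bounded cohomology}, in A f\^ete of topology, Academic
Press, 1988, 233--257.

\bibitem[NR1]{NR1} T.~Napier, M.~Ramachandran, \textit{Thompson's group
$F$ is not K\"ahler}, in Topological and asymptotic aspects of group
theory, Contemp. Math. \textbf{394}, Amer. Math. Soc., 2006, 197--201.

\bibitem[NR2]{NR2} T.~Napier, M.~Ramachandran, \textit{Filtered ends,
proper holomorphic mappings of K\"ahler manifolds to Riemann surfaces,
and K\"ahler groups}, Geom. Funct. Anal. \textbf{17} (2008),
1621--1654.

\bibitem[NR3]{NR3} T.~Napier, M.~Ramachandran, \textit{$L^2$
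Castelnuovo-de Franchis, the cup product lemma, and filtered ends of
K\"ahler manifolds}, arXiv:0711.1155.

\bibitem[Na]{Na} A.~Navas, \textit{Actions de groupes de Kazhdan sur le
cercle}, Ann. Sci. \'Ecole Norm. Sup. \textbf{35} (2002), 749--758.

\bibitem[PY]{PY} G.~Prasad, S.-K.~Yeung, \textit{Fake projective
planes}, Invent. Math. \textbf{168} (2007), 321--370; Addendum,
arXiv:0906.4932.

\bibitem[Sa]{Sa} J.~H.~Sampson, \textit{Applications of harmonic maps
to K\"ahler geometry}, Contemp. Math. \textbf{49}, Amer. Math. Soc.,
1986, 125--134.

\bibitem[Si]{Si} Y.-T.~Siu, \textit{The complex-analyticity of harmonic
maps and the strong rigidity of compact K\"ahler manifolds}, Ann. of
Math. \textbf{112} (1980), 73--111.

\bibitem[Th]{Th} W.~Thurston, \textit{Three-manifolds, foliations and
circles, II}, unfinished manuscript, 1998.

\bibitem[We]{We} H.~Weyl, \textit{The concept of a Riemann surface},
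3rd ed., Addison-Wesley, 1964.

\bibitem[W1]{W1} D.~Witte, \textit{Arithmetic groups of higher
$\mathbb Q$-rank cannot act on $1$-manifolds}, Proc. Amer. Math. Soc.
\textbf{122} (1994), 333--340.

\bibitem[W2]{W2} D.~Witte Morris, \textit{Amenable groups that act on
the line}, Algebr. Geom. Topol. \textbf{6} (2006), 2509--2518.

\end{thebibliography}

\end{document}
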